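\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\pa}{\partial}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\V}{\mathcal V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{The Sharp Time Scale for Small Solutions of the Kirchhoff Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the exponent of the time during which \emph{every} small smooth solution of the Kirchhoff equation stays small. On the interval and on tori of any dimension, all data of size $\varepsilon$ in $H^s\times H^{s-1}$ give solutions that exist and remain small up to time $\varepsilon^{-6+O(1/s)}$. The previous lifespan bound for all data was $\varepsilon^{-4}$. Conversely, some data of size $\varepsilon$ reach size $\varepsilon^{-1}$ before time $\varepsilon^{-6-O(1/s)}$. Hence almost global stability requires an exceptional set beyond the exponent $6$. The first result rests on an ordering property of triple resonances. The second comes from Arnold diffusion, transmitted through a chain of $O(|\ln\varepsilon|)$ locked resonances.
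\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

We study small solutions of
\begin{equation}\label{K}
\pa_{tt}u-\Big(1+\int_\Omega|\nabla u|^2dx\Big)\Delta u=0 .
\end{equation}
Either $\Omega=(0,\pi)$ with Dirichlet conditions, in which case we put $d=1$, or $\Omega=\mathbb T^d$ and $u$ has zero mean. With $v=\pa_tu$, the equation is Hamiltonian with energy
\[
H=\tfrac12\|v\|_{L^2}^2+\tfrac12\|\nabla u\|_{L^2}^2+\tfrac14\|\nabla u\|_{L^2}^4 .
\]
We use the norms $\|(u,v)\|_s^2=\|(-\Delta)^{s/2}u\|^2_{L^2}+\|(-\Delta)^{(s-1)/2}v\|^2_{L^2}$. The Cauchy problem is locally well-posed for $s\ge3/2$ \cite{AP}, and analytic data give global solutions \cite{Be}.

For data of size $\varepsilon$, Baldi and Haus proved existence up to time $\varepsilon^{-4}$ \cite{BH20}. They reached $\varepsilon^{-6}$ under a nonresonance condition on the data \cite{BH22}. On the interval, Liu and Xiang \cite{LX} obtained existence and stability up to time $\varepsilon^{-r}$ for every $r$, when $s$ is large and the data avoid a set of small Gaussian measure. It is natural to ask which time scale holds without any exceptional set. Our first result is a lower bound.

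\begin{theorem}\label{th1}
Let $s>3/2$ and $r=6-\frac{6}{4s-3}$ if $d=1$. Let $s\ge5/2$ and $r=6-\frac{18}{4s+3}$ if $d\ge2$. There are $\varepsilon_0,c,C>0$ such that, whenever $\|(u,v)(0)\|_s\le\varepsilon\le\varepsilon_0$, the solution of \eqref{K} exists and satisfies
\[
\|(u,v)(t)\|_s\le C\varepsilon^{1/2}\qquad\text{for }|t|\le c\,\varepsilon^{-r}/|\ln\varepsilon| .
\]
\end{theorem}

For $d=1$ the exponent increases from the value $4$ of \cite{BH20} at $s=3/2$ to $6$ as $s\to\infty$. Our second result shows that the limit $6$ cannot be improved.

\begin{theorem}\label{th2}
There are absolute constants $s_0,C$ with the following property. For each of the above domains, each $s\ge s_0$ and all sufficiently small $\varepsilon$, equation \eqref{K} has a solution with finite Fourier support such that
\[
\|(u,v)(0)\|_s\le\varepsilon,\qquad \|(u,v)(T)\|_s\ge\varepsilon^{-1}\qquad\text{for some }0<T\le\varepsilon^{-6-C/s}.
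\]
\end{theorem}

Let $r(s)$ be the supremum of the exponents $r$ such that, for small $\varepsilon$, all solutions of initial size $\varepsilon$ have norm at most $1$ up to time $\varepsilon^{-r}$. The two theorems give
\[
r(s)=6+O(1/s).
\]
By continuous dependence on the data \cite{AP}, the growth in Theorem \ref{th2} occurs on an open set. So for $r>6$ and large $s$, the exceptional set in \cite[Theorem 1.1]{LX} necessarily has positive measure.

The solutions in Theorem \ref{th2} are global, and their norm $\|\cdot\|_{3/2}$ stays small up to time $T$. We therefore obtain no upper bound on the lifespan. We also do not determine the time needed merely to double the norm.

Long time stability for Hamiltonian PDEs is usually proved by Birkhoff normal forms with external parameters \cite{BG}, or by rational normal forms in which the amplitudes serve as parameters \cite{BFG,LX}. In the other direction, growth of Sobolev norms from small data was obtained for the Schr\"odinger equation on $\mathbb T^2$ in \cite{CKSTT}, and for one dimensional quasi-linear models in \cite{MM,LMMT}. Matching stability and instability times were obtained in \cite{YL} for equations constructed for that purpose. For Kirchhoff equations, the blow-up example of \cite{GG} uses an external force and a specially built nonlinearity.

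The closest earlier work on instability for \eqref{K} is due to Baldi, Giuliani, Guardia and Haus \cite{BGGH}. They realized coupled pendula by resonant triples of modes, and obtained chaotic oscillations of size $\varepsilon^2$ in the norm up to time $\varepsilon^{-3}|\ln\varepsilon|$. We borrow from them the idea of building a horseshoe from such triples.

We now describe the main points. Let $X_k$ denote the squared size of the mode $k$ in the norm $\|\cdot\|_{3/2}$, and let $a$ be the typical size of $X_k$, roughly $\varepsilon^2$. The nonlinear frequency shift of the mode $k$ is proportional to $X_k$.

{\bf (i) Ordering of triple resonances.} A triple $\alpha+\beta=\lambda$ exchanges energy at rate $a^2$, but only while $X_\alpha+X_\beta$ is close to $X_\lambda$. Thus the highest frequency must carry the largest amplitude. Triples cannot feed a weak tail of high modes, however resonant the low modes are. The next interactions have rate $a^3$, which gives Theorem \ref{th1}.

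{\bf (ii) Transfer at rate $a^3$.} A pair of low modes with difference $h$ can move a wave packet from $k$ to $k+h$. This happens at rate close to $a^3$ if the packet has size close to $a$. During the transfer, the detuning sweeps an interval of length comparable to that size, and it must be compensated. The chaotic motions of triples have frequencies of order $a^{3/2}$, which are far too small to do this directly.

{\bf (iii) Gear trains.} We lock $O(|\ln a|)$ triples at their hyperbolic equilibria, in such a way that a phase difference is doubled at each level. A chaotic pendulum acts on the bottom of this train and controls the detuning at the top. A second train supplies the energy. The idea that logarithmically many degrees of freedom allow diffusion in polynomial time is due to Bourgain and Kaloshin \cite{BK}; see also \cite{B04}. Here the perturbation is given, and only the Fourier support and the amplitudes can be chosen.

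{\bf (iv) Feedback.} The pendulum kicks the train by Arnold's mechanism \cite{Ar}. As in \cite{BrG}, we steer slow variables by choosing the itinerary in a horseshoe. We choose it by a feedback rule that keeps the transfer in phase.

The paper is organized as follows. Section \ref{s2} contains the normal forms. Section \ref{s3} constructs the set of modes. Section \ref{s4} eliminates the locked variables and proves the steering lemma. Theorem \ref{th1} is proved in Section \ref{s5}, using only Subsection \ref{s23}. Theorem \ref{th2} is proved in Section \ref{s6}.

\section{Resonant normal form}\label{s2}

\subsection{Finite dimensional normal form}
Fix $0<\eta\le10^{-3}$. For small $a>0$ put
\[
\delta=a^\eta,\qquad K=\delta^{-1/C_*}.
\]
We write $A\lesssim B$, or $A=O_*(B)$, if $|A|\le K^CB$ for small $a$, where $C$ is an absolute constant independent of $C_*$. We write $A\approx B$ if $A\lesssim B\lesssim A$. Only finitely many such $C$ occur, and we fix $C_*$ so large that $K^C\le\delta^{-1/10}$ for all of them. The symbol $o(1)$ refers to $a\to0$. All dimensions below are $\lesssim1$, so the choice among $\ell^p$ norms is immaterial.

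Let $\mathcal K\subset[1,2K]$ be a set of integers. The functions $u=\sqrt{2/\pi}\sum_{k\in\mathcal K}u_k\sin kx$ form an invariant subsystem of \eqref{K} on $(0,\pi)$, whose solutions are global. Put
\[
z_k=k^{3/2}u_k+\ii k^{1/2}v_k,\qquad z_k^2=-X_k\exp(-\ii\theta_k),\qquad e_k=X_k/k ,
\]
with $X_k\ge0$. Hamilton's equations are $\dot\theta_k=4k^2\pa_{X_k}H$ and $\dot X_k=-4k^2\pa_{\theta_k}H$.

A \emph{resonance} is a nonzero $n\in\mathbb Z^{\mathcal K}$ with $\sum n_kk=0$. Its \emph{order} is $\sum|n_k|$, and we put $U_n=\prod e_k^{|n_k|}$. It is \emph{simple} if $|n_k|\le1$ for all $k$, and $\pm n$ are the only resonances of order at most $4$ supported in the support of $n$.

\begin{lemma}\label{nf}
On the region $\sum X_k\lesssim a$ there is a canonical map $\Phi$, with $\Phi_k(z)=z_k(1+O_*(a))$, such that
\[
H\circ\Phi=H_2+H_4+H_6+H_8+H_{\ge10},\qquad H_2=\tfrac12\sum e_k,\quad H_4=\tfrac14H_2^2+\tfrac1{32}\sum e_k^2 .
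\]
Here $H_{2j}$ is a combination, with coefficients $\lesssim1$, of terms $X^\alpha U_n\exp(\ii n\cdot\theta)$ of degree $2j$ in $z$, where $n$ is zero or a resonance. For $2\le j\le4$, the contributions of $H_{2j}$ to $\dot\theta_k$ and $\dot X_k/X_k$ are $O_*(a^{j-1})$, and so are their Lipschitz constants in the variables $(\theta,\ln X)$. The same holds for $H_{\ge10}$ with $j=5$.
\end{lemma}

\begin{proof}
Perform three steps of Birkhoff normalization. The divisors are nonzero integers, so the generating polynomials have coefficients $\lesssim1$, and their flows are defined on a complex ball of radius $K^{-C}$. The term $H_4$ is the average of $\frac14(\sum k^2u_k^2)^2$ under the linear flow.

All these functions are even in each $z_k$. By the Schwarz lemma, the part of $H_{2j}$ or $H_{\ge10}$ that depends on $z_k$ is $O_*(X_ka^{j-1})$. This bound persists when $(\theta,\ln X)$ is moved by a complex amount at most $1$ in each coordinate. Cauchy's estimates give the derivative bounds. The bound for $\Phi_k$ follows in the same way.
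\end{proof}

\subsection{Two resonant coefficients}
The first coefficient below is known from \cite{BH21}. The second one drives the transfer.

\begin{lemma}\label{coef}
Let $n$ be a simple resonance of order $r+1\in\{3,4\}$. The terms of $H_{2r+2}$ that contain $\exp(\pm\ii n\cdot\theta)$ add up to $c_rU_n\cos(n\cdot\theta)$, where $c_2=3/128$ and $c_3=9/512$.
\end{lemma}

\begin{proof}
Restrict to the modes $k_0,\dots,k_r$ in the support of $n$, and put $\lambda_j=n_{k_j}k_j$. We use the time change of \cite{BH20,LX}. In the original variables set
\[
c=\Big(1+\sum k^2u_k^2\Big)^{1/2},\quad d\tau=c\,dt,\quad w_k=\big(k^{3/2}c^{1/2}u_k+\ii k^{1/2}c^{-1/2}v_k\big)^2 .
\]
Let $(P_j,M_j)$ be $(w_{k_j},\bar w_{k_j})$ if $\lambda_j>0$, and $(\bar w_{k_j},w_{k_j})$ otherwise. Put $x_j=|w_{k_j}|$, $g_j=\operatorname{sgn}\lambda_j/(8\ii)$, $\varrho=c^3$ and $\beta=\varrho'/(6\varrho)$, where the prime is $d/d\tau$. Direct differentiation gives
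\begin{equation}\label{spin}
\begin{gathered}
P_j'=-2\ii\lambda_jP_j+2\beta x_j,\qquad M_j'=2\ii\lambda_jM_j+2\beta x_j,\\
x_j'=\beta(P_j+M_j),\qquad \varrho'=6\sum g_j(P_j-M_j).
\end{gathered}
\end{equation}
The normal form action $\mathcal X=X_{k_0}\circ\Phi^{-1}$ is a power series in $(x,P,M)$ with linear part $x_0$. Since $n$ is simple, $\mathcal X'=\gamma\prod P_j+\bar\gamma\prod M_j$ up to terms of higher order, for some constant $\gamma$.

To find $\gamma$, work in $\mathbb C[W_0,\dots,W_r]/(W_0^2,\dots,W_r^2)$ with the derivation $\pa W_j=-2\ii\lambda_jW_j$. Write $[F]_I$ for the coefficient of $\prod_{i\in I}W_i$ in $F$. We seek $x_j,P_j,M_j$ divisible by $W_j$, with linear parts $0,W_j,0$, which solve \eqref{spin} with $\pa$ in place of $d/d\tau$ up to multiples of $W_0\cdots W_r$. The divisors in this recursion do not vanish, because $n$ is simple. Substitute the result in $\mathcal X'$. A $\pa$-derivative has no term $W_0\cdots W_r$, so
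\[
\gamma=[\beta(P_0+M_0)]_{0\dots r}.
\]

The recursion gives $[\beta]_j=g_j$, $[\varrho]_j=3/(8k_j)$ and $[x_j]_{ij}=g_i/(-2\ii(\lambda_i+\lambda_j))$. The series $P_j$, $M_j$ and $\varrho$ have no quadratic terms. For $r=3$, with $\Pi_{ijl}=(\lambda_i+\lambda_j)(\lambda_j+\lambda_l)(\lambda_i+\lambda_l)$,
\[
[P_j-M_j]_{ijl}=-\frac{g_ig_l\lambda_j}{\Pi_{ijl}},\qquad
[P_j+M_j]_{ijl}=-\frac{g_ig_l(\lambda_i+\lambda_j+\lambda_l)}{\Pi_{ijl}} .
\]
Expanding $\beta=\frac16\pa\ln\varrho$ and using $\sum\lambda_j=0$, we find that $\gamma$ equals
\begin{equation}\label{gam}
\frac{\ii\lambda_0}{3}(-1)^{r-1}(r-1)!\prod_{j=1}^r\frac{3}{8k_j},
\end{equation}
plus, when $r=3$, the two sums
\[
\sum_{j=1}^3g_j[P_j-M_j]_{123}+\sum_{j=1}^3g_j[P_0+M_0]_{0il},\qquad\{i,j,l\}=\{1,2,3\}.
\]
Since $\Pi_{0il}=\Pi_{123}$, these sums are $\pm g_1g_2g_3\lambda_0/\Pi_{123}$ and cancel. To leading order, $\prod P_j=(-1)^{r+1}U_n\exp(-\ii n\cdot\theta)\prod k_j$. Comparing \eqref{gam} with Hamilton's equations gives $c_r=\frac16(r-1)!(3/8)^r$.
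\end{proof}

\subsection{The normal form of Baldi and Haus}\label{s23}
For Theorem \ref{th1} we need a normal form with infinitely many modes. The following result is proved in \cite[Section 2]{BH22}, building on \cite{BH20,BH21}. It is recalled in this form in \cite[Section 2]{BGGH}. Put $m=1$ if $d=1$, $m=2$ if $d\ge2$, and $\Gamma=\{|k|:0\ne k\in\mathbb Z^d\}$.

\begin{lemma}\label{BH}
Let $u$ solve \eqref{K} on $\mathbb T^d$, with $\|(u,v)\|_{m+1/2}$ sufficiently small on a time interval. There are functions $S_\lambda(t)\ge0$ and $B_\lambda(t)\in\mathbb C$, $\lambda\in\Gamma$, with $|B_\lambda|\le S_\lambda$, such that $S_\lambda$ is comparable to $\sum_{|k|=\lambda}(\lambda|u_k|^2+\lambda^{-1}|v_k|^2)$ and the following holds. Put $X_\lambda=\lambda^2S_\lambda$ and $Z_{\alpha\beta\lambda}=B_\alpha B_\beta\bar B_\lambda$ for $\alpha+\beta=\lambda$. If $A\ge\sum\lambda^{2m}S_\lambda$, then
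\begin{align}
\dot S_\lambda&=-\frac3{16}\sum_{\alpha+\beta=\lambda}\alpha\beta\lambda\im Z_{\alpha\beta\lambda}+\frac38\sum_{\beta+\lambda=\alpha}\alpha\beta\lambda\im Z_{\beta\lambda\alpha}+O(A^3S_\lambda),\label{BH1}\\
\dot Z_{\alpha\beta\lambda}&=-\frac{\ii}2(X_\alpha+X_\beta-X_\lambda)Z_{\alpha\beta\lambda}+O(A^2S_\alpha S_\beta S_\lambda).\label{BH2}
\end{align}
All constants are independent of $\alpha,\beta,\lambda$ and of the solution.
\end{lemma}

\section{The resonant set}\label{s3}

\subsection{Modes and resonances}
Choose integers $m_1,m_2$ such that, within a factor $2$,
\[
2^{m_1}=a^{-1/2}\delta^{1/2},\qquad 2^{m_2}=a^{-1/2}\delta^{3/2}.
\]
The set $\mathcal K$ consists of the following modes.
\begin{itemize}
\item \emph{Gear pairs} $\{x_\pi,x_\pi+h\}$. The label $\pi$ is either the reference label $\mathrm r$, or $(i,n)$ with $i=1,2$ and $0\le n\le m_i$.
\item A mode $b$ and three \emph{wave pairs} $\{x_\pi,x_\pi+b\}$, with $\pi=\mathrm w_0,\mathrm w_1,\mathrm w_2$.
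\item \emph{Test modes} $k_n=k_0+nh$, $0\le n\le n_*$, where $n_*$ is the first index with $k_{n_*}\ge K$.
\item The \emph{rings} defined below.
\end{itemize}
Write the pair $\pi$ as $\{x_\pi,x_\pi+h_\pi\}$. For a vector $Y$ indexed by modes, put $\Delta_\pi(Y)=Y_{x_\pi+h_\pi}-Y_{x_\pi}$. We want to impose, for $i=1,2$ and $0\le n<m_i$, the relations
\begin{equation}\label{rel}
\Delta_{(i,n)}+\Delta_{(i,n)}-\Delta_{\mathrm r}-\Delta_{(i,n+1)}=0,\qquad
\Delta_{\mathrm w_i}-\Delta_{\mathrm w_0}+\Delta_{\mathrm r}-\Delta_{(i,0)}=0 .
\end{equation}
Write each of them, in the displayed order, as $\sum_{j=1}^4s_j\Delta_{\pi_j}=0$ with $s_j=\pm1$. Attach to it a ring of eight modes $y_0,\dots,y_7$, defined from $y_0$ by
\begin{equation}\label{ring}
y_j=y_{j-1}+s_j(x_{\pi_j}+h_{\pi_j}),\qquad y_{4+j}=y_{3+j}-s_jx_{\pi_j},\qquad 1\le j\le4 .
\end{equation}
Since $\sum s_jh_{\pi_j}=0$, the ring closes: $y_8=y_0$. Each of its eight equations is a resonance of order $3$, which we call a \emph{lock}.

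The \emph{generators} are the $x_\pi$, the $y_0$ of each ring, $b$ and $k_0$. There are $O(|\ln a|)$ of them. Let $h$ be a prime between $|\ln a|^{30}$ and $2|\ln a|^{30}$. Choose the generators successively so that no nontrivial integer combination of them, with coefficients of $\ell^1$ norm at most $30$, is divisible by $h$. At each step only $O(|\ln a|^{29})$ residues are forbidden. So each generator can be placed in any interval of length $h$, and we require
\begin{itemize}
\item $k_0$ and the $x_\pi$ of the gear pairs to lie in $[h,2h)$;
\item $b\in[m_2h,m_2h+h)$, and the $x_\pi$ of the wave pairs to lie in $[b,b+h)$;
\item $y_0\in[20h,21h)$ for the first relations in \eqref{rel}, and $y_0\in[20b,20b+h)$ for the second.
\end{itemize}
All modes are then positive. Let $\mathcal F$ be the set of modes other than the test modes. Its elements are bounded by a power of $|\ln a|$.

Every mode is a formal integer combination of the generators and $h$. Assigning real values to these symbols produces a vector $\xi\in\mathbb R^{\mathcal K}$, which we call \emph{formal}.

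\begin{lemma}\label{res}
The modes are distinct. Every resonance $n$ of order at most $4$ satisfies $n\cdot\xi=0$ for all formal $\xi$. Up to sign:
\begin{enumerate}
\item the resonances of order $3$ are the locks and the three \emph{waves} $b+x_{\mathrm w_i}=(x_{\mathrm w_i}+b)$;
\item a resonance of order $4$ involving a test mode either consists of test modes only, or is a \emph{hop} $(x_\pi+h)-x_\pi+k_n-k_{n+1}=0$ with $\pi$ a gear pair.
\end{enumerate}
Locks, waves and hops are simple.
\end{lemma}

\begin{proof}
Each mode involves generators with total weight at most $6$. By reduction modulo $h$, a relation of order at most $4$ therefore holds only if it holds formally.

Call the \emph{content} of a mode its part involving generators other than $b$. The mode $b$ has content zero, and each member of a pair and each test mode has a single generator as content. By \eqref{ring}, the contents of two modes of a ring differ by weight $1$ if they are adjacent, and by weight at least $2$ otherwise. This uses that the repeated pair in \eqref{rel} occupies the positions $1$ and $2$. In particular the modes are distinct.

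If a resonance of order $3$ contains a ring mode, the coefficient of $y_0$ forces exactly two modes of that ring, with opposite signs. They must be adjacent, so the resonance is a lock. Otherwise, by parity of the contents, it consists of $b$ and two modes of equal content that differ by $b$. This is a wave.

Suppose that a resonance of order $4$ contains test modes and other modes. The coefficient of $k_0$ forces two test modes of opposite signs. The two remaining modes then have equal content and differ by a multiple of $h$, so they form a gear pair. Simplicity follows by comparing the coefficients of the generators and of $h$.
\end{proof}

\subsection{The constraint space}
Equip $\mathbb R^{\mathcal F}$ with the scalar product $\la Y,\tilde Y\ra=\sum Y_k\tilde Y_k/k^2$ and the norm $|\cdot|$. Let $\V$ be the common kernel of the locks, viewed as linear forms. Summing the locks of a ring gives the corresponding relation in \eqref{rel}. Conversely, values on the pairs that satisfy \eqref{rel}, together with arbitrary values at $b$ and at each $y_0$, extend uniquely to an element of $\V$. Define the linear forms
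\[
S_i=\Delta_{(i,m_i)}-\Delta_{\mathrm r},\qquad \Theta=\Delta_{(2,m_2)},\qquad
\chi_i(Y)=Y_b-\Delta_{\mathrm w_i}(Y),\qquad \phi=\chi_0 .
\]
On $\V$, for $i=1,2$, the relations \eqref{rel} give
\begin{equation}\label{gear}
\Delta_{(i,n)}=\Delta_{\mathrm r}+2^{n-m_i}S_i,\qquad \chi_i=\phi-2^{-m_i}S_i .
\end{equation}
Let $\V'=\V\cap\ker\phi$ and $\V_0=\V'\cap\ker S_1\cap\ker S_2$. Thus $\V_0$ consists of the restrictions to $\mathcal F$ of formal vectors. Let $f\in\V$ be orthogonal to $\V'$, with $\phi(f)=1$. For a linear form $L$, let $L'\in\V'$ represent its restriction to $\V'$.

\begin{lemma}\label{lin}
The map from $\mathbb R^{\mathcal F}$ to the values of all the locks has a right inverse of norm $\lesssim1$. So does $(S_1,S_2):\V'\to\mathbb R^2$. Moreover,
\[
|f|\approx1,\qquad \Theta(f)=o(1),\qquad \la\Theta',S_2'\ra\ge1 .
\]
\end{lemma}

\begin{proof}
Prescribe values of size at most $1$ for the locks. Their sums prescribe values of size at most $8$ for the left sides of \eqref{rel}. Set $\Delta_{\mathrm r}=\Delta_{(i,m_i)}=\Delta_{\mathrm w_0}=0$. Solve the first relations for $\Delta_{(i,n)}$ from the top down, and the second ones for $\Delta_{\mathrm w_i}$. Each step down divides by $2$, so the solution is bounded. Then solve along each ring.

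Given $S_1,S_2$, use \eqref{gear} with $\Delta_{\mathrm r}=\Delta_{\mathrm w_0}=0$ and with value zero at $b$ and at all $x_\pi$ and $y_0$. The entries decay geometrically down each train. So this element of $\V'$ has norm at most $C(|S_1|+|S_2|)/h$. This gives the second right inverse, and also $|\Theta'|\ge h/C$.

We have $|\Theta(Y)|+|S_2(Y)|\le Ch|Y|$. For $Y\in\V$, summing the squares of the first identity in \eqref{gear} over the second train gives $m_2^{1/2}|\Delta_{\mathrm r}(Y)|\le Ch|Y|$. Hence
\[
\la\Theta',S_2'\ra=|\Theta'|^2-\la\Theta',\Delta_{\mathrm r}'\ra\ge h^2/(2C^2)\ge1 .
\]
Finally, the coordinate vector at $b$ lies in $\V$, has norm $1/b$, and has $\phi=1$. Therefore $1/(Cb)\le|f|\le1/b$ and $|\Theta(f)|\le Ch/b=o(1)$.
\end{proof}

\subsection{The amplitudes}
Let $0<\mu_2<\mu_1<1/2$ be absolute constants, to be fixed in Section \ref{s4}, and put $\mu_0=1$. Write $U_i$ for the quantity $U_n$ of the $i$-th wave. We define a base point $X^*\in\V'$. First put
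\[
X^*_b=\Delta_{\mathrm w_0}(X^*)=\delta a,\qquad X^*_{y_0}=20a,\qquad X^*_{x_\pi}=a
\]
for every ring, and for $\pi=\mathrm w_0$ and every gear pair. This determines $U_0(X^*)$. Next define $\nu>0$ and the remaining differences by
\begin{equation}\label{base}
\nu^2=\frac{3U_0(X^*)}{128|f|^2},\qquad S_1(X^*)=4\nu2^{m_1},\qquad S_2(X^*)=-\nu2^{m_2},\qquad\Theta(X^*)=0 .
\end{equation}
Finally choose $X^*_{x_{\mathrm w_i}}\in(0,a)$ so that $U_i(X^*)=\mu_iU_0(X^*)$ for $i=1,2$. Then $X^*_k>0$ and $X^*_k\approx a$ for $k\ne b$, and
\[
\nu\approx\delta^{1/2}a^{3/2},\qquad S_1(X^*)\approx\delta a,\qquad -S_2(X^*)=\Delta_{\mathrm r}(X^*)\approx\delta^2a .
\]
By \eqref{gear},
\begin{equation}\label{off}
\Delta_\pi(X^*)\ge\tfrac12|S_2(X^*)|\qquad\text{for every gear pair }\pi\ne(2,m_2).
\end{equation}

\section{Reduction and steering}\label{s4}

\subsection{A horseshoe}
Consider the forced pendulum
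\begin{equation}\label{pend}
\frac{d\varphi}{d\sigma}=p,\qquad \frac{dp}{d\sigma}=\sin\varphi+\mu_1\sin(\varphi-\sigma).
\end{equation}

\begin{lemma}\label{horse}
There are $\mu_1,c_*>0$, an integer $N$, and local coordinates $(x_u,x_s)$ near a point of the $(\varphi,p)$ plane with the following property. Let $\mathcal P$ be the time $2\pi N$ map of \eqref{pend}, followed by $\varphi\mapsto\varphi-2\pi$. Fix a number $T$ and a sign $\pm$. Then the graph of any $1$-Lipschitz function $x_s:[-1,1]\to[-1,1]$ of $x_u$ contains an arc such that:
\begin{enumerate}
\item the image of the arc under $\mathcal P$ is the graph of a $\frac12$-Lipschitz function $[-2,2]\to[-\frac12,\frac12]$, and $\mathcal P$ expands differences in $x_u$ along the arc by a factor at least $3$;
\item each solution starting on the arc satisfies $\pm\int_0^{2\pi N}\sin(\varphi+\sigma/4-T)\,d\sigma\ge2c_*$.
\end{enumerate}
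\end{lemma}

\begin{proof}
For $\mu_1=0$, the separatrix is $\varphi_0=4\arctan e^\sigma$. For real $\kappa\ne0$,
\[
F(\kappa):=\int_{\mathbb R}(e^{\ii\varphi_0}-1)e^{-\ii\kappa\sigma}d\sigma=-2\pi\kappa\Big(\frac1{\sinh(\pi\kappa/2)}+\frac1{\cosh(\pi\kappa/2)}\Big)\ne0 .
\]
The Melnikov function $\int\varphi_0'\sin(\varphi_0-\sigma-\sigma_0)d\sigma=F(1)\im e^{-\ii\sigma_0}$ has simple zeros. For small $\mu_1$, Melnikov's theorem \cite[Section 4.5]{GH} gives a hyperbolic $2\pi$-periodic solution $\varphi_{\rm per}$ near $0$. It also gives a transverse homoclinic solution $\varphi_{\rm hom}$ that goes once around the cylinder. By uniform exponential convergence,
\[
M=\int_{\mathbb R}(e^{\ii\varphi_{\rm hom}}-e^{\ii\varphi_{\rm per}})e^{\ii\sigma/4}d\sigma
\]
has modulus close to $|F(-1/4)|$. Fix $\mu_1$ so that $M\ne0$.

Take coordinates in which the local invariant manifolds of the period map are the axes. Rescale a square of small size $\rho$ to $[-1,1]^2$. Choose four consecutive points $q_0,\dots,q_3$ of the homoclinic orbit on the local unstable manifold. We take them so close to the fixed point that the stable manifold through each of them crosses the square almost vertically. Each graph in the statement meets these four curves with uniform transversality. For large $N$, the inclination lemma \cite[Section 6.2]{KH} gives an arc satisfying (1) around each of the four intersection points.

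The fixed point and the homoclinic orbit form a hyperbolic set. So there is $\vartheta<1$ such that, after $j\le N$ periods, an orbit from the $l$-th arc is within $C\rho(\vartheta^j+\vartheta^{N-j})$ of the orbit of $q_l$. Take $N$ divisible by $4$. Then $\varphi_{\rm per}$ contributes zero to $\int_0^{2\pi N}e^{\ii\varphi+\ii\sigma/4}d\sigma$. A delay of the homoclinic solution by one period multiplies $M$ by $\ii$. So on the four arcs this integral is close to $M,\ii M,-M,-\ii M$ in some order, if $\rho$ is small and $N$ is large. One of the arcs satisfies (2) with $c_*=|M|/4$.
\end{proof}

\subsection{Elimination of the locks}
We work in the coordinates of Lemma \ref{nf}. Put $\sigma=\nu t$, $Y=X/(4\nu)$ on $\mathcal F$, $Y^*=X^*/(4\nu)$ and $\ell_n=\ln X_{k_n}$. By Lemmas \ref{nf}, \ref{coef} and \ref{res}, for $k\in\mathcal F$,
\begin{equation}\label{slow}
\begin{aligned}
\frac{d\theta_k}{d\sigma}&=Y_k+\frac{k(2+H_2)}\nu+O_*(a^{1/2}\delta^{-1/2}),\\
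\frac{dY_k}{d\sigma}&=\sum_{n}\kappa_nk^2n_k\sin(n\cdot\theta)+O_*(a\delta^{-1}),\qquad \kappa_n=\frac{3U_n}{128\nu^2}.
\end{aligned}
\end{equation}
The sum runs over the locks and the waves. The first equation also holds for the test modes, with $X_k/(4\nu)$ in place of $Y_k$, and $d\ell_n/d\sigma=O_*(a^{3/2}\delta^{-1/2})$. The error terms satisfy the same bounds in Lipschitz norm with respect to $(\theta,\ln X)$. At $X^*$, we have $\kappa_n\approx\delta^{-1}$ for the locks and $\kappa_n=\mu_i|f|^2$ for the $i$-th wave.

We treat all angles as real variables. On $\mathcal F$, decompose orthogonally
\[
\theta=\theta'+\varphi f+\theta^\perp,\qquad Y=Y'+pf+Y^\perp,\qquad \theta',Y'\in\V',\quad\theta^\perp,Y^\perp\perp\V .
\]
Put $T_i=2^{-m_i}S_i(\theta'+\varphi f)$, and collect the slow variables in
\[
y=\big(\theta',\ (\theta_{k_n})_n,\ a^{-1/4}Y',\ (a^{-3/4}\ell_n)_n\big).
\]
Let $C_1$ be a constant that exceeds $|p|+1$ along the solutions in Lemma \ref{horse}. Define the convex region
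\[
\mathcal D=\big\{|p|\le C_1,\quad |Y'-Y^*|\le\delta^{5/2}a/\nu,\quad \ell_n\le\ln(10\delta^3a)\text{ for all }n\big\}.
\]

\begin{lemma}\label{red}
There is a globally defined Lipschitz system for $(\varphi,p,y)$ with the following properties. As long as they stay in $\mathcal D$, its orbits lift to solutions of the full system with $\theta^\perp=o(1)$ and $Y^\perp\lesssim1$. For $|p|\le C_1$ it has the form
\begin{equation}\label{redeq}
\frac{d\varphi}{d\sigma}=p+o(1),\qquad \frac{dp}{d\sigma}=\sin\varphi+\sum_{i=1,2}\mu_i\sin(\varphi-T_i)+o(1),
\end{equation}
where the errors are $o(1)$ in the uniform and Lipschitz norms. The Lipschitz constant of $dy/d\sigma$ is at most $a^{1/5}$, and
\begin{equation}\label{Ti}
\frac{dT_1}{d\sigma}=1+O_*(\delta^{3/2}),\qquad \frac{dT_2}{d\sigma}=-\frac14+O_*(\delta^{1/2}).
\end{equation}
\end{lemma}

\begin{proof}
The vector $(k^2n_k)_k$ represents the form $n$. So the lock forces in \eqref{slow} are orthogonal to $\V$. The vector $(k)_k$ lies in $\V_0$. By \eqref{gear}, the projection of \eqref{slow} on $\V'$ gives
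\begin{equation}\label{Yp}
\frac{dY'}{d\sigma}=-\sum_{i=1,2}2^{-m_i}\kappa_iS_i'\sin\chi_i(\theta)+O_*(a\delta^{-1}),
\end{equation}
where $\kappa_i$ is the coefficient of the $i$-th wave and $\chi_i(\theta)=\varphi-T_i+O_*(\theta^\perp)$. The projection on $f$ gives \eqref{redeq}, up to terms $O_*(\theta^\perp)$. Here we use that on $\mathcal D$ the coefficients $\kappa_n$ have relative variation $O_*(\delta^{3/2})$ for waves and $O_*(\delta^{5/2})$ for locks.

The bounds \eqref{Ti} follow from \eqref{base} and the definition of $\mathcal D$. By \eqref{slow} and \eqref{Yp}, every component of $dy/d\sigma$ has Lipschitz constant $O_*(a^{1/4}\delta^{-3/2})$. For example, $d\theta'/d\sigma$ depends on $a^{-1/4}Y'$ with a factor $O_*(a^{1/4})$, and on $a^{-3/4}\ell_n$ with a factor $O_*(a^{7/4}/\nu)$.

Now put $q=(n\cdot\theta)_n$ and $\tilde q=(n\cdot Y)_n$, with $n$ ranging over the locks. Then
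\[
\frac{dq}{d\sigma}=\tilde q+O_*(a^{1/2}\delta^{-1/2}),\qquad \frac{d\tilde q}{d\sigma}=G\,(\kappa_n\sin q_n)_n+O_*(1),
\]
where $G$ is the Gram matrix of the locks. By Lemma \ref{lin}, its eigenvalues are $\approx1$. Let $D=\operatorname{diag}(\kappa_n(X^*))$ and $B=(D^{1/2}GD^{1/2})^{1/2}$. Put
\[
x_\pm=(\delta D)^{1/2}q\pm B^{-1}(\delta D)^{1/2}\tilde q .
\]
Then $dx_\pm/d\sigma=\pm Bx_\pm+R_\pm$, and the least eigenvalue of $B$ is $\Lambda_0\approx\delta^{-1/2}$. On $\{|x|\le\delta^{1/4}\}\times\mathcal D$, we have $R_\pm\lesssim\delta^{1/4}$. On the same set, $R_\pm$ and the vector field for $\zeta=(\varphi,p,y)$ have Lipschitz constants $L\lesssim1$. Extend these functions by composing them with the nearest point projection onto this convex set.

Since $L/\Lambda_0=o(1)$, the Lyapunov--Perron method applies. For a bounded $1$-Lipschitz function $x=\mathfrak h(\zeta)$, solve the $\zeta$ equation with $x=\mathfrak h(\zeta)$. Two solutions separate at most like $\exp(2L|\sigma|)$. Define the new value $\mathfrak h(\zeta(0))$ from the unique bounded solution of $dx_\pm/d\sigma=\pm Bx_\pm+R_\pm(\mathfrak h(\zeta(\sigma)),\zeta(\sigma))$. This map is a contraction in the uniform norm. Its fixed point is an invariant graph with
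\[
|\mathfrak h|\lesssim\delta^{1/4}/\Lambda_0\lesssim\delta^{3/4},\qquad \operatorname{Lip}\mathfrak h\lesssim L/\Lambda_0\lesssim\delta^{1/2}.
\]
The restriction of the system to this graph has all the stated properties.
\end{proof}

\subsection{The steering lemma}
Call a curve in the $(\varphi,p,y)$ space \emph{$j$-admissible} if, after subtracting $2\pi j$ from $\varphi$, it is a graph over $x_u\in[-1,1]$ on which
\begin{itemize}
\item $|x_s|\le1$ and $|T_1-2\pi Nj|\le\delta$;
\item $x_s$ is $1$-Lipschitz and $y$ is $a^{1/6}$-Lipschitz.
\end{itemize}

\begin{lemma}\label{steer}
There is $\mu_2>0$ such that the following holds for small $a$. Given a $j$-admissible curve and a sign $\pm$, there are a time $\bar\sigma=2\pi N+o(1)$ and an arc of the curve that the reduced flow maps in time $\bar\sigma$ onto a $(j+1)$-admissible curve. Along every orbit from this arc,
\[
\pm\int_0^{\bar\sigma}\sin(\varphi-T_2)\,d\sigma\ge c_* .
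\]
\end{lemma}

\begin{proof}
Let $T_1^0,T_2^0$ be the values of $T_1,T_2$ at one point of the curve. Put $\bar\sigma=2\pi N(j+1)-T_1^0$. The Lipschitz constant of $T_i$ is $O_*(2^{-m_i})$. So by \eqref{Ti}, all orbits from the curve end with $|T_1-2\pi N(j+1)|\le\delta$.

By \eqref{redeq} and Gronwall's inequality, the $(\varphi,p)$ component of the flow differs from that of \eqref{pend} by $O(\mu_2)+o(1)$. This holds in the uniform and Lipschitz norms along the curve. Take the arc of Lemma \ref{horse} with $T=T_2^0$, and fix $\mu_2$ small. The integral bound follows. Moreover, a subarc is mapped onto a $1$-Lipschitz graph over $[-1,1]$ with $|x_s|\le1$, and differences in $x_u$ are at least doubled.

Two points at distance $l$ in $x_u$ have images whose $y$ components differ by at most $(a^{1/6}+Ca^{1/5})l\le2a^{1/6}l$. Hence the new curve is admissible.
\end{proof}

We call each such time interval a \emph{block}.

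\section{Proof of Theorem \ref{th1}}\label{s5}

By odd extension and a constant rescaling of $u$, it suffices to treat $\mathbb T^d$. By reversibility we may take $t\ge0$. In this section only, put
\[
a=\varepsilon^2,\qquad K=a^{-1/(4s+6m-9)},\qquad A=C_0K^{2m-1}a,\qquad \vartheta=C_0K^{3-2s}a,
\]
with $C_0$ a large constant. Then $\vartheta^2$ is comparable to $A^3$, and $A^{-3}$ is comparable to $\varepsilon^{-r}$. Call $\lambda\in\Gamma$ \emph{high} if $\lambda>K$. Conservation of energy gives
\begin{equation}\label{low}
\sum_\lambda\lambda S_\lambda\le Ca .
\end{equation}
Assume that, on a time interval,
\begin{equation}\label{boot}
S_\lambda(t)\le2S_\lambda(0)\qquad\text{for all high }\lambda .
\end{equation}
Since $\sum\lambda^{2s-1}S_\lambda(0)\le Ca$, it follows from \eqref{low} and \eqref{boot} that
\[
\sum_\lambda\lambda^{2m}S_\lambda\le A,\qquad \sum_{\lambda>K}X_\lambda\le2\vartheta .
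\]

Fix a high $\lambda$. Write \eqref{BH1} as $\dot S_\lambda=\sum_\tau c_\tau\im Z_\tau+O(A^3S_\lambda)$. Each triple $\tau$ consists of $\lambda$ and two partners $\alpha,\beta$, and one partner determines the other in at most two ways. Since $\lambda\le\alpha+\beta$,
\begin{equation}\label{cz}
|c_\tau Z_\tau|\le S_\lambda\frac{X_\alpha X_\beta}{\min(\alpha,\beta)} .
\end{equation}
This bound holds for every frequency $\lambda$, high or not. It implies
\begin{equation}\label{rate}
|\dot X_\gamma|\le CA^2X_\gamma\qquad\text{for all }\gamma\in\Gamma .
\end{equation}

Let $\Omega_\tau$ be the detuning in \eqref{BH2}, so that $\dot Z_\tau=-\frac\ii2\Omega_\tau Z_\tau+O(A^2S_\alpha S_\beta S_\lambda)$. The key observation is that
\begin{equation}\label{order}
X_\alpha+X_\beta\ge8\vartheta\quad\Longrightarrow\quad \Omega_\tau\ge\tfrac12(X_\alpha+X_\beta).
\end{equation}
Indeed, if $\alpha+\beta=\lambda$, then $\Omega_\tau=X_\alpha+X_\beta-X_\lambda$ and $X_\lambda\le2\vartheta$. If $\beta+\lambda=\alpha$, then $\alpha$ is also high, and $\Omega_\tau=X_\beta+X_\lambda-X_\alpha\ge X_\alpha+X_\beta-4\vartheta$.

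Take a smooth function $\chi:\mathbb R\to[0,1]$ with $\chi=0$ on $[0,8]$ and $\chi=1$ on $[16,\infty)$. Put $\chi_\tau=\chi((X_\alpha+X_\beta)/\vartheta)$ and
\[
\tilde S_\lambda=S_\lambda-\sum_\tau\frac{2c_\tau\chi_\tau}{\Omega_\tau}\operatorname{Re}Z_\tau .
\]
By \eqref{rate} and \eqref{order},
\[
\Big|\frac{\chi_\tau}{\Omega_\tau}\Big|\le\frac2{X_\alpha+X_\beta},\qquad
\Big|\frac d{dt}\frac{\chi_\tau}{\Omega_\tau}\Big|\le\frac{CA^2}{X_\alpha+X_\beta}.
\]
Also $\sum_\tau\min(X_\alpha,X_\beta)\le CA$. Hence $|\tilde S_\lambda-S_\lambda|\le CAS_\lambda$. Integrating term by term and using \eqref{BH2}, we get
\[
\frac{d\tilde S_\lambda}{dt}=\sum_\tau(1-\chi_\tau)c_\tau\im Z_\tau+O(A^3S_\lambda).
\]

In the remaining sum, both $X_\alpha$ and $X_\beta$ are at most $16\vartheta$. By \eqref{cz}, the triples with a high partner contribute at most $C\vartheta^2S_\lambda$. In the other triples, $\alpha$ and $\beta$ are at most $K$. Since $\alpha^2,\beta^2,\lambda^2$ are integers and one of $\alpha,\beta,\lambda$ is the sum of the other two, all three are integer multiples of the square root of the square-free part of $\lambda^2$. So these triples contribute at most $C\vartheta^2S_\lambda\sum_{j\le K}1/j$. Therefore
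\[
|d\tilde S_\lambda/dt|\le CA^3|\ln\varepsilon|\,\tilde S_\lambda .
\]
For $t\le cA^{-3}/|\ln\varepsilon|$, this improves the constant $2$ in \eqref{boot} to $3/2$, uniformly in $\lambda$. By \eqref{rate}, the assumption \eqref{boot} then persists for a further time $cA^{-2}$. The norm $\|\cdot\|_{m+1/2}$ stays small, so the solution continues by the local theory \cite{AP,BH20}. Thus \eqref{boot} holds on the whole interval. Finally, \eqref{low} and \eqref{boot} give
\[
\|(u,v)(t)\|_s^2\le CK^{2s-2}a\le Ca^{1/2},
\]
because $2(2s-2)\le4s+6m-9$. \qed

\section{Proof of Theorem \ref{th2}}\label{s6}

We work on $(0,\pi)$. The case of $\mathbb T^d$ follows by taking odd functions of $x_1$ and rescaling $u$ by a constant. We return to the parameters of Section \ref{s2}, and put
\[
\Lambda=|\ln a|^2,\qquad \mathcal J=\delta^3a/K^2,\qquad T_*=a^{-3}\delta^{-4},\qquad w=a^{1/4}.
\]
The initial curve is the $0$-admissible curve on which $x_s=0$, $\theta'=0$, $Y'=Y^*$, the test phases vanish, and
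\[
X_{k_0}=k_0^2\mathcal J,\qquad X_{k_n}=\exp(-\Lambda)\quad(n\ge1).
\]

\subsection{The feedback rule}
The phase of the hop from $k_n$ to $k_{n+1}$ with the gear pair $\pi$ is
\[
\psi_n^\pi=\Delta_\pi(\theta)+\theta_{k_n}-\theta_{k_{n+1}}.
\]
Write $\psi_n$ for this phase when $\pi=(2,m_2)$. Define
\begin{align*}
\bar\psi_n&=\Theta(\theta')+\Theta(f)\frac{T_1}N+\theta_{k_n}-\theta_{k_{n+1}},\\
\omega_n&=\Theta(Y')+\Theta(f)\frac{2^{-m_1}S_1(Y')}N+\frac{X_{k_n}-X_{k_{n+1}}}{4\nu}.
\end{align*}
Along a sequence of blocks, $\varphi-T_1/N$ is bounded. Since $\Theta(f)=o(1)$, we have $\psi_n=\bar\psi_n+o(1)$. By \eqref{slow}, \eqref{Yp} and Lemma \ref{lin}, orbits in $\mathcal D$ satisfy
\begin{equation}\label{ctrl}
\frac{d\bar\psi_n}{d\sigma}=\omega_n+o(w),\qquad
\frac{d\omega_n}{d\sigma}=-\gamma\big(\sin(\varphi-T_2)+o(1)\big),
\end{equation}
where
\[
\gamma=2^{-m_2}\mu_2|f|^2\la\Theta',S_2'\ra\approx a^{1/2}\delta^{-3/2}.
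\]
The first train contributes only $O_*(\delta\gamma)$ to the second equation, and the test modes contribute $O_*(a)$. Note that $w^2=o(\gamma)$ and $\gamma=o(w)$.

By Lemma \ref{steer}, we can choose the sign of the increment of $\omega_n$ in each block. The size of this increment lies between $c_*\gamma/2$ and $C\gamma$. On an admissible curve that meets $\mathcal D$, the quantities $\omega_n$, $w\bar\psi_n$ and $\ell_n$ oscillate by at most $O_*(a^{5/12})$.

We apply Lemma \ref{steer} repeatedly, basing each decision on the values at one point of the current curve. The blocks are grouped into \emph{steps} $n=0,\dots,n_*-1$. In step $n$ we proceed as follows.
\begin{enumerate}
\item While $|\omega_n|>w$, we move $\omega_n$ toward zero.
\item Then we fix the number $\psi^*\in-\frac\pi2+2\pi\mathbb Z$ nearest to $\bar\psi_n$. From then on we choose the sign of the increment of $\omega_n$ opposite to the sign of $\Sigma=\omega_n+w(\bar\psi_n-\psi^*)$.
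\item The step ends with the first block after which $\ell_{n+1}-\ell_n\ge\Lambda$.
\end{enumerate}
Continue for a total time exceeding $T_*$, with arbitrary signs after the last step. Choose an orbit that ends on the final curve. It meets every earlier curve.

We study this orbit on the largest time interval, before $T_*$ and before the end of the last step, on which it stays in $\mathcal D$ and
\begin{equation}\label{inactive}
\ell_l\le-\Lambda/2\qquad\text{for }l\ne n,n+1\text{ during step }n .
\end{equation}
On this interval it lifts to a solution of the Kirchhoff equation. We shall show that the interval reaches the end of the last step.

In step $n$, initially $|\omega_n|\lesssim\delta^3a/\nu$. For $n=0$ this follows from $\Theta(Y^*)=0$, and for $n\ge1$ from the bound on $\omega_{n-1}$ obtained next. By \eqref{ctrl}, stage (1) takes a time $t\lesssim\delta^3a/(\nu^2\gamma)\lesssim a^{-5/2}$.

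At the start of stage (2), $|\Sigma|\le5w$. As long as $|\omega_n|\le20w$, the second term of $\Sigma$ changes by $O(w^2)=o(\gamma)$ per block. So, within $O(w/\gamma)=o(1/w)$ blocks, $|\Sigma|$ falls below $a^{2/5}$, and it stays there. After that,
\[
d\bar\psi_n/d\sigma=-w(\bar\psi_n-\psi^*)+o(w).
\]
This keeps $|\omega_n|\le10w$. Consequently, apart from an initial time $O_*(a^{-5/2})$ in step $n$,
\begin{equation}\label{hold}
\sin\psi_n\le-\tfrac9{10},\qquad \Theta(X)=X_{k_{n+1}}-X_{k_n}+O_*(\nu).
\end{equation}
At all times,
\begin{equation}\label{Th}
\Theta(X)\lesssim\delta^3a .
\end{equation}

\subsection{Transfer of the packet}
For formal $\xi$, the quantity $\sum\xi_kX_k/k^2$ Poisson commutes with $H_2+\dots+H_8$, by Lemma \ref{res}. In particular, $I=\sum_nX_{k_n}/k_n^2$ satisfies $\dot I=O_*(a^4I)$. Hence
\begin{equation}\label{action}
I=\mathcal J(1+o(1)).
\end{equation}
By Lemmas \ref{nf}, \ref{coef} and \ref{res},
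\begin{equation}\label{ell}
\dot\ell_l=4c_3k_l\sum_\pi e_{x_\pi}e_{x_\pi+h}\big(e_{k_{l+1}}\sin\psi_l^\pi-e_{k_{l-1}}\sin\psi_{l-1}^\pi\big)+O_*(\delta^9a^3).
\end{equation}
The sum is over the gear pairs, and terms with an absent test mode are omitted. The error accounts for the resonances among four test modes and for $H_{\ge10}$. Its integral up to time $T_*$ is $o(1)$. The same is true of all terms containing a factor $e_{k_l}$ with $l$ as in \eqref{inactive}. Since $\dot\ell_l\lesssim a^3$, the initial parts of all the steps also contribute only $o(1)$ to each $\ell_l$.

Each term in the sum has the form $A\sin\psi$, with
\[
A\lesssim a^3,\qquad \dot A\lesssim a^2A,\qquad \dot\psi=\Omega+O_*(a^2),\qquad\dot\Omega\lesssim a^3,
\]
where $\Omega=\frac14(\Delta_\pi(X)+X_{k_l}-X_{k_{l+1}})$ if $\psi=\psi_l^\pi$. On any time interval on which $|\Omega|\gtrsim\delta^3a$, integration by parts gives
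\begin{equation}\label{ibp}
\int A\sin\psi\,dt\lesssim\frac{a^3}{\delta^3a}+T_*\frac{a^6}{(\delta^3a)^2}\lesssim a\delta^{-10}.
\end{equation}
By \eqref{off} and the definition of $\mathcal D$, this applies to all terms with $\pi\ne(2,m_2)$. So, up to a total change $o(1)$ in each $\ell_l$, only the pair $(2,m_2)$ remains in \eqref{ell}.

With $x=x_{(2,m_2)}$, put
\[
r_n=4c_3k_nk_{n+1}\mathcal J\,\frac{X^*_xX^*_{x+h}}{x(x+h)}\approx\delta^3a^3 .
\]
Consider two times $t_1<t_2$ in step $n$, after its initial part. By \eqref{hold}, \eqref{action} and \eqref{ell},
\begin{equation}\label{grow}
\big[\ell_{n+1}-\ell_n\big]_{t_1}^{t_2}\ge\tfrac12r_n(t_2-t_1)-o(1).
\end{equation}

The only other modes affected in step $n$ are $k_{n-1}$ and $k_{n+2}$, through $\psi_{n-1}$ and $\psi_{n+1}$. By \eqref{hold}, the corresponding values of $4\Omega$ are
\[
X_{k_{n+1}}-2X_{k_n}+O_*(\nu)\qquad\text{and}\qquad 2X_{k_{n+1}}-X_{k_n}+O_*(\nu).
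\]
Both have modulus $\gtrsim\delta^3a$ when $|\ell_{n+1}-\ell_n|\ge2$. By \eqref{grow}, this condition holds outside one interval of length $O(1/r_n)$. On that interval the two terms have size $O(r_n)$, and elsewhere \eqref{ibp} applies. Thus $\ell_{n-1}$ and $\ell_{n+2}$ change by $O(1)$ in step $n$.

It follows that $\ell_l=-\Lambda+O(1)$ before step $l-1$. At the end of step $l$ we have $\ell_l\le-\Lambda$, by the stopping rule and \eqref{action}. Afterwards $\ell_l\le-\Lambda+O(1)$. This improves \eqref{inactive}. By \eqref{grow}, step $n$ lasts at most $O(\Lambda/r_n)+O_*(a^{-5/2})$. So all the steps together take a time $O_*(a^{-3}\delta^{-3})=o(T_*)$.

\subsection{Confinement}
It remains to show that the orbit does not reach the boundary of $\mathcal D$. The bound for $p$ holds strictly along blocks. The bound for $\ell_n$ holds strictly by \eqref{action}, since $k_n\le2K$.

Put $Z=4\nu(Y'-Y^*)\in\V'$. Then $Z(0)=0$, and $Z\lesssim\delta^{5/2}a$ in $\mathcal D$. Extend $\xi\in\V_0$ to a formal vector with $\xi_{k_n}=n\Delta_{\mathrm r}(\xi)$. The corresponding almost conserved quantity gives
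\begin{equation}\label{mom}
\la\xi,Z\ra\lesssim|\Delta_{\mathrm r}(\xi)|\,\delta^3a+|\xi|a^5T_* .
\end{equation}
Hence
\[
Z=P_1S_1'+P_2S_2'+O_*(\delta^3a),\qquad P_1,P_2\lesssim\delta^{5/2}a,
\]
by Lemma \ref{lin}, where the error term is the projection of $Z$ on $\V_0$.

Next we use the energy. The time derivatives of $H_4+H_6+H_8$ and of $H_2^2$ come only from $H_{\ge10}$, and they are $O_*(a^6)$. So $\sum e_k^2$ varies by $O_*(a^3\delta^{-4})$. The test modes contribute $O_*(\delta^6a^2)$ to this sum, and $pf+Y^\perp$ contributes $O_*(\nu^2)$. Therefore $|X^*+Z|^2-|X^*|^2\lesssim\delta^6a^2$, and so
\begin{equation}\label{en}
\la X^*,Z\ra\lesssim\delta^5a^2 .
\end{equation}

Let $\xi^*$ be the projection of $X^*$ on $\V_0$. By Lemma \ref{lin}, $X^*-\xi^*\lesssim\delta a$. Thus $\Delta_{\mathrm r}(\xi^*)\lesssim\delta a$, and \eqref{mom} gives $\la\xi^*,Z\ra\lesssim\delta^4a^2$. Subtracting this from \eqref{en}, we obtain
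\[
P_1S_1(X^*)+P_2S_2(X^*)\lesssim\delta^4a^2 .
\]
Since $S_1(X^*)\approx\delta a$ and $|S_2(X^*)|\approx\delta^2a$, this gives $P_1\lesssim\delta^3a$. By \eqref{Th}, $\Theta(Z)\lesssim\delta^3a$. Since $\la\Theta',S_2'\ra\ge1$, also $P_2\lesssim\delta^3a$. So $Z\lesssim\delta^3a$, which is strictly better than the bound defining $\mathcal D$. The bootstrap is complete.

\subsection{Conclusion}
At the end of the last step, at a time $T\le T_*$, we have $X_{k_{n_*}}\ge\delta^3a/2$ by \eqref{action}. The map $\Phi$ changes each $X_k$ by a factor $1+o(1)$. Also $\|(u,v)\|_s^2=\sum k^{2s-3}X_k$ in the original variables. Therefore
\[
\|(u,v)(0)\|_s^2\le|\ln a|^{C_s}a,\qquad \|(u,v)(T)\|_s^2\ge\tfrac13K^{2s-3}\delta^3a .
\]
For the first bound, recall that $k_0$ and the modes in $\mathcal F$ are bounded by a power of $|\ln a|$, and that $\exp(-\Lambda)$ is smaller than every power of $a$.

Given $s$, take $\eta=3C_*/(2s-3)$, which is at most $10^{-3}$ for $s\ge s_0$, and take $a=\varepsilon^{2+\eta}$. Then $K^{2s-3}=a^{-3}$. For small $\varepsilon$, the initial norm is at most $\varepsilon$, the final norm is at least $\varepsilon^{-1}$, and
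\[
T\le a^{-3-4\eta}\le\varepsilon^{-6-12\eta}.
\]
This proves Theorem \ref{th2}. \qed

\end{document}
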